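\documentclass[12pt,a4paper,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\bar g}
\newcommand{\bn}{\bar\nabla}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\bRo}{\mathring{\bar R}}
\newcommand{\Lie}{\mathrm{Lie}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Def}{Def}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
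\newtheorem*{Claim}{Claim}
\newtheorem*{Claim1}{Claim 1}
\newtheorem*{Claim2}{Claim 2}
\numberwithin{equation}{section}

\title[Long-time analysis of Ricci flow in high dimensions]{Long-time analysis of Ricci flow in high dimensions: every closed manifold is a factor of an Einstein manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed $3$-manifold carries a long-time existent Ricci flow only if it is aspherical. We show that in high dimensions no restriction of this kind can be inherited by direct factors. For every closed manifold $B$ we find a complex surface $F$ such that $B \times F^k$ admits a negative Einstein metric for all large $k$, and hence a non-singular Ricci flow with curvature bounded by $Ct^{-1}$. In particular, every finitely presented group is a direct factor of the fundamental group of a closed Einstein manifold.

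The Einstein metrics are long-time limits of Ricci flows on high fiber powers of a family of K\"ahler--Einstein surfaces over $B$. We control these flows by estimates that do not depend on the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}
This paper concerns the question of which closed manifolds carry a Ricci flow that exists for all time with curvature bounded by $Ct^{-1}$. The simplest such flows are $g_t = (1+2t)g$, where $\Ric_g = -g$. Informally, we prove the following. The full statement is Theorem \ref{Thm:main}.

\begin{quote}
\textit{Let $B$ be any closed manifold. Then there is a closed manifold $N$ such that $B \times N$ admits an Einstein metric of negative scalar curvature, and hence a non-singular, long-time existent Ricci flow with curvature bounded by $Ct^{-1}$.}
\end{quote}

In dimension $3$ the question has a complete answer. Building on Perelman's work \cite{Per}, Bamler \cite{BamII} proved under a topological condition that the Ricci flow with surgery is eventually non-singular and obeys the bound $Ct^{-1}$. He then removed this condition \cite{BamLT}. It follows that a closed $3$-manifold carries a long-time existent flow exactly if it is aspherical. For recent work on the asymptotics of these flows see \cite{Lot26}. In dimension $4$ there are still obstructions, which come from the Gauss--Bonnet formula. They apply to Einstein metrics \cite[Chapter 6]{Bes} and to normalized flows of bounded curvature \cite{FZZ}.

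In higher dimensions the non-collapsed part of a long-time existent flow is still asymptotically Einstein \cite{BamST}. So one needs to understand the topology of Einstein manifolds, and here there is a wide gap. On the one hand, it is a long-standing question whether every closed manifold of dimension at least $5$ admits an Einstein metric (see \cite{Bes}). On the other hand, the closed negative Einstein manifolds of which we are aware are very special. Up to products and finite covers, they are locally symmetric spaces, K\"ahler manifolds \cite{Aub,Yau}, and manifolds obtained from locally symmetric ones by Dehn filling \cite{And,BamDF} or by branched covering \cite{FP,HJ}. Our result says that topological restrictions which pass to direct factors do not exist, either for Einstein metrics or for long-time existent flows.

We need two definitions. We write $L = -\Delta - 2\Ro$ for the Einstein operator on symmetric $2$-tensors, where $(\Ro h)_{ij} = R_{iajb}h^{ab}$.

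\begin{Definition}[Einstein family] \label{Def:family}
Let $B$ be a closed manifold of dimension $m \geq 1$. An \emph{Einstein family over $B$} consists of
\begin{enumerate}[label=(\roman*)]
\item a smooth fiber bundle $\pi : X \to B$ with closed, connected fibers $X_b$,
\item metrics $\gamma_b$ on $X_b$ with $\Ric_{\gamma_b} = -\gamma_b$, which depend smoothly on $b$,
\item a finite group $G$ that acts smoothly on $X$ and maps each fiber isometrically to itself.
\end{enumerate}
Its \emph{$k$th fiber power} is $M_k = \{ (y_1, \ldots, y_k) \in X^k : \pi(y_1) = \ldots = \pi(y_k) \}$.
\end{Definition}

The derivative of $\frac12\gamma_b$ in the direction $v \in T_bB$ is defined up to a Lie derivative. It has a unique trace-free and divergence-free representative $S(v)$, which is $G$-invariant and satisfies $LS(v) = 0$ (see Lemma \ref{Lem:horizontal}).

\begin{Definition}[stable and complete] \label{Def:complete}
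An Einstein family is \emph{stable and complete} if for every $b \in B$ the restriction of $L$ to the $G$-invariant symmetric $2$-tensors on $X_b$ is non-negative, and $S$ maps $T_bB$ isomorphically onto the kernel of this restriction.
\end{Definition}

\begin{Theorem} \label{Thm:main}
For every closed smooth manifold $B$ there are a compact complex surface $F$ with ample canonical bundle and a number $k_0$ such that $B \times F^k$ admits a metric $g$ with $\Ric_g = -g$ for all $k \geq k_0$.
\end{Theorem}

This is a combination of the following two results. The first one is a general method for producing Einstein metrics.

\begin{Theorem} \label{Thm:flow}
Consider a stable and complete Einstein family. If $k$ is large enough, then the Ricci flow $(g_t)$ on $M_k$ starting from the metric $\bg$ of \eqref{eq:gbar} exists for all $t \geq 0$ and satisfies $|{\Rm_t}| \leq C_k(t+1)^{-1}$. As $t \to \infty$, the metrics $(1+2t)^{-1}g_t$ subconverge smoothly, modulo diffeomorphisms, to a metric $g$ on $M_k$ with $\Ric_g = -g$.
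\end{Theorem}

\begin{Theorem} \label{Thm:families}
Over every closed manifold $B$ of positive dimension there is a stable and complete Einstein family whose fibers are K\"ahler--Einstein surfaces and whose underlying smooth bundle is trivial.
\end{Theorem}

Every finitely presented group is the fundamental group of a closed manifold. Every finite simplicial complex is a retract of one, namely of the double of a regular neighborhood in Euclidean space. So we obtain:

\begin{Corollary}
Every finite simplicial complex is a retract of a closed Einstein manifold. Every finitely presented group is a direct factor of the fundamental group of a closed Einstein manifold. In particular, there are closed Einstein manifolds whose fundamental groups have unsolvable word problem.
\end{Corollary}

The paper is arranged as follows. Section \ref{sec:prelim} collects known facts. In section \ref{sec:geometry} we define $\bg$ and compute its curvature and its Einstein operator. Section \ref{sec:tools} contains the dimension-free parabolic estimates. In section \ref{sec:prep}, which can be read independently of sections \ref{sec:geometry} and \ref{sec:tools}, we construct line arrangements over $B$ and the associated surfaces. The three theorems are proved in section \ref{sec:main}.

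\subsection{Remarks on the result and on earlier work}
Theorem \ref{Thm:main} is of interest even for simple $B$. For $B = S^1$ it gives a negative Einstein metric on a manifold with a free circle action. This manifold also carries the product flow, which collapses everywhere at scale $\sqrt t$. So its thick part, unlike that of a $3$-manifold, is not determined by the topology. If $B$ is a connected sum, then we obtain a Ricci flow in which the neck of $B$ never pinches. We note that Deruelle and Ozuch \cite{DO} have constructed long-time existent flows in dimension $4$ by resolving Einstein orbifolds. Those flows develop orbifold points after rescaling and do not obey the bound $Ct^{-1}$.

Our result has limitations. It does not decide whether $B$ itself is Einstein, and $k_0$ is not explicit. We do not claim that the Einstein metrics are stable under perturbations that break their symmetry. The surfaces $F$ are not simply connected, so we leave open whether every finitely presented group is exactly the fundamental group of an Einstein manifold.

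Several earlier ideas enter the proof. In algebraic geometry, high fiber powers are used to overcome the curvature of the base \cite{CHM,Abr}. Equation \eqref{eq:phi} below is the real analogue of Schumacher's equation for holomorphic families \cite{Sch}. If the family in Theorem \ref{Thm:flow} is holomorphic, then the Einstein metric on $M_k$ can also be obtained from the theorem of Aubin and Yau. For a general base there is no complex structure and no reduction to a scalar equation. Related fibered constructions appear in \cite{Fin} and, for flat fibers, in \cite{Lot10}. Section \ref{sec:prep} combines Nash's algebraic models \cite{Nas}, the encoding of equations by incidences due to von Staudt and Mn\"ev \cite{Mne,KM}, and Hirzebruch's covers \cite{Hir}. Vakil \cite{Vak} used incidences and abelian covers to prescribe the singularities of moduli spaces. Our problem differs from his in that we need a compact real family without degenerate members and without additional parameters. To avoid degenerations we split each equation into generic summands, a device known in cryptography as masking \cite{ISW}.

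\subsection{Outline of the proof}
If a metric on $X$ changes slowly along the base, then its horizontal Ricci curvature is roughly $-|S|^2$. So the Einstein equation forces the fiber to change by a definite amount per unit of horizontal length, and there is no small parameter. On the $k$th fiber power, however, this change is shared among $k$ factors. The base then has size $\sqrt k$, and each factor changes at the rate $\eps = k^{-1/2}$. This leads to a metric $\bg$ on $M_k$ with $|{\Ric_{\bg} + \bg}| = O(\eps)$, where $|\cdot|$ is the Hilbert--Schmidt norm (see Proposition \ref{Prop:Ric}).

The price is that $\dim M_k \to \infty$, so that Sobolev and Schauder estimates on $M_k$ are useless. We use the Ricci--DeTurck flow instead. Its non-linear terms contain no trace of a single unknown tensor, so the maximum principle gives derivative estimates that do not depend on the dimension. It then suffices to show that solutions of the linearized equation decay uniformly in $k$ (see Proposition \ref{Prop:decay}).

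We prove this decay for solutions that are invariant under $G^k$ and under permutations of the factors. By Wang's Harnack inequality, such a solution quickly spreads evenly over the factors. The spectral gap on two factors at a time then removes everything except one mode, in which all factors move through the family in the same direction. Since the family is complete, this mode is a reparameterization of the base, and the DeTurck gauge damps it at a definite rate.

For Theorem \ref{Thm:families} we write $B$ as a component of a real algebraic set, and then as a family of real line arrangements with constant incidences and no other deformations. Hirzebruch's covers turn these arrangements into K\"ahler--Einstein surfaces. The group $G$ consists of the deck transformations and complex conjugation. The former remove all deformations that do not come from the arrangement, and the latter removes those that are not real.

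\section{Preliminaries} \label{sec:prelim}
Our conventions are $\Delta = \tr\nabla^2$ and $\Ric_{ij} = g^{ab}R_{iajb}$.

\begin{Lemma} \label{Lem:horizontal}
An Einstein family has a unique horizontal distribution $H$ such that for every horizontal lift $\xi$ the tensor $S(\xi) = \frac12 \Lie_\xi\gamma$ is trace-free and divergence-free on each fiber. This distribution is $G$-invariant and $LS(\xi) = 0$. The vertical part $\Omega(\xi,\eta)$ of the bracket of two horizontal lifts is divergence-free on each fiber.
\end{Lemma}

\begin{proof}
Let $\mathcal B h = -\Div h + \frac12 d\tr h$ be the Bianchi operator of a fiber. For a vertical field $Y$ we have $\mathcal B(\Lie_Y\gamma) = (1-\Delta)Y^\flat$, and $1-\Delta$ is invertible. So every vector field on $B$ has a unique lift $\xi$ with $\mathcal B S(\xi) = 0$. This defines $H$, which is $G$-invariant by uniqueness. In this gauge the linearized Einstein equation reads $LS(\xi) = 0$. Its trace is $(2-\Delta)\tr S(\xi) = 0$. So $\tr S(\xi) = 0$, and then $\Div S(\xi) = 0$. In particular, horizontal lifts preserve the volume densities of the fibers, and hence so does $\Omega(\xi,\eta)$.
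\end{proof}

We will use the following three known results.

\begin{Proposition}[\cite{Aub,Yau,Koi}, see also {\cite[Chapter 12]{Bes}}, \cite{DWW}] \label{Prop:KE}
Let $(F,J)$ be a compact complex manifold with ample canonical bundle.
\begin{enumerate}[label=(\alph*)]
\item There is a unique K\"ahler metric $\gamma$ with $\Ric_\gamma = -\gamma$. It depends smoothly on $J$ in smooth families, and it is preserved by holomorphic and antiholomorphic automorphisms.
\item The operator $L$ of $\gamma$ is non-negative. Its kernel consists of $J$-anti-invariant tensors and is preserved by $h \mapsto h(J\cdot,\cdot)$. Raising an index embeds this kernel into the space of harmonic $(0,1)$-forms with values in $T^{1,0}F$, that is, into $H^1(F,T_F)$.
\end{enumerate}
\end{Proposition}

\begin{Proposition}[\cite{Wan}] \label{Prop:Wang}
Let $P_t = e^{t\Delta}$ be the heat semigroup of a closed Riemannian manifold, of any dimension, with $\Ric \geq -K$, where $K > 0$. Then for all $f \geq 0$,
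\[ (P_tf(x))^2 \leq P_t(f^2)(y) \exp\Big( \frac{K\dist^2(x,y)}{1-e^{-2Kt}} \Big). \]
\end{Proposition}

\begin{Proposition}[{\cite[Lemma 2.1]{Shi}}] \label{Prop:Shi}
Let $g$ and $\bg$ be metrics with Levi-Civita connections $\nabla$ and $\bn$, and let $W^s = g^{pq}(\nabla-\bn)^s_{pq}$. Then
\begin{align*}
(-2\Ric_g + \Lie_Wg)_{ij} ={}& g^{ab}\bn_a\bn_b g_{ij} - g^{ab}g_{ip}\bg^{pq}\bar R_{jaqb} - g^{ab}g_{jp}\bg^{pq}\bar R_{iaqb} \\
&+ \tfrac12 g^{ab}g^{pq}\big( \bn_ig_{pa}\bn_jg_{qb} + 2\bn_ag_{jp}\bn_qg_{ib} - 2\bn_ag_{jp}\bn_bg_{iq} \\
&\qquad\qquad\qquad - 2\bn_jg_{pa}\bn_bg_{iq} - 2\bn_ig_{pa}\bn_bg_{jq} \big).
\end{align*}
\end{Proposition}

It will be important that in each of the last five terms both contractions run from one factor $\bn g$ to the other.

\section{The geometry of fiber powers} \label{sec:geometry}
In this section and the next we fix a stable and complete Einstein family and a metric $\beta_0$ on $B$. We write $M = M_k$ and $\eps = k^{-1/2}$, and we assume that $k$ is large.

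\begin{quote}
\textit{Constants $C, c > 0$ may depend on the family and on the orders of the tensors involved, but never on $k$.}
\end{quote}

\subsection{The approximate solution}
Let $V$ be the vertical bundle of $X$ and identify $H$ with $\pi^*TB$. The pointwise inner product $\langle S(\xi),S(\eta)\rangle$ defines a symmetric bilinear form $\langle S,S\rangle$ on $H$. Let $\varphi$ be the bilinear form on $H$ that solves
\begin{equation} \label{eq:phi}
\varphi - \tfrac12\Delta_\gamma\varphi = \langle S,S\rangle
\end{equation}
on every fiber. Since $S$ is injective, the strong maximum principle shows that $\varphi$ is positive definite. So $c\beta_0 \leq \varphi \leq C\beta_0$.

The tangent bundle of $M$ splits as $V_1 \oplus \ldots \oplus V_k \oplus H$. Let $A$ be a section of $(V^*)^{\otimes\mu} \otimes (H^*)^{\otimes\nu}$ over $X$ that does not depend on $k$, and let $A_i$ be its pull-back under the $i$th projection $M \to X$. We say that $\Sigma A = A_1 + \ldots + A_k$ is a tensor \emph{of type $(\mu,\nu)$}. From now on, $V$ stands for $V_1 \oplus \ldots \oplus V_k$, and $\gamma$, $S$, $\Omega$ stand for $\Sigma\gamma$, $\Sigma S$, $\Sigma\Omega$. These are the objects of Lemma \ref{Lem:horizontal} for the family $M \to B$. We set
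\begin{equation} \label{eq:gbar}
\beta = \Sigma\varphi, \qquad Q = \langle S,S\rangle, \qquad \bg = \gamma + \beta.
\end{equation}
If $\Delta_V = \Delta_1 + \ldots + \Delta_k$ is the Laplacian along the fibers of $M$, then \eqref{eq:phi} gives
\begin{equation} \label{eq:beta}
\tfrac12\Delta_V\beta = \beta - Q.
\end{equation}
The group generated by $G^k$ and the permutations of the factors acts on $M$ and preserves all these objects. We call a tensor \emph{invariant} if it is preserved by this group.

Below, $Y, Z$ denote vertical and $\xi, \eta$ horizontal vectors. Define a connection $D$ on $TM$ as follows. On $H$ it is the pull-back of the Levi-Civita connection of $\beta_0$. On $V$ it is given by
\[ D_YZ = \nabla^\gamma_YZ, \qquad D_\xi Z = [\xi,Z] + S(\xi)Z \quad \text{for horizontal lifts } \xi. \]
This connection preserves $H$ and each $V_i$. On $V_i$ it is pulled back from $X$. It is compatible with the metric $g_0 = \gamma + k\beta_0$, which satisfies $cg_0 \leq \bg \leq Cg_0$. All norms will be Hilbert--Schmidt norms with respect to $g_0$, and we write $|u|_l = |u| + |Du| + \ldots + |D^lu|$. The torsion of $D$ is given by
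\[ \Tor(Y,Z) = 0, \qquad \Tor(\xi,Y) = S(\xi)Y, \qquad \Tor(\xi,\eta) = -\Omega(\xi,\eta). \]
Its curvature $R^D$ on $V$ is a sum of tensors of types $(4,0)$, $(3,1)$ and $(2,2)$. The first of these is the curvature $R^\gamma$ of the fibers. On $H$, the curvature is pulled back from $B$.

\subsection{Counting powers of $k$}
We write $A = O(\eps^j)$ if $|D^lA| \leq C_l\eps^j$ for all $l \geq 0$.

\begin{Lemma} \label{Lem:count}
Let $A$ be of type $(\mu,\nu)$.
\begin{enumerate}[label=(\alph*)]
\item If $\mu \geq 1$, then $A = O(\eps^{\nu-1})$. If $\mu = 0$, then $A = O(\eps^{\nu-2})$.
\item Suppose that $A$ is contracted with a tensor $u$ in such a way that at least one vertical index of $A$ is contracted and at least one remains free. Then the result has norm at most $C\eps^\nu|u|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Each of the $k$ summands of $A$ has norm at most $C\eps^\nu$, and they are pairwise orthogonal if $\mu \geq 1$. The tensor $DA$ is a sum of tensors of types $(\mu+1,\nu)$ and $(\mu,\nu+1)$. This proves (a). In (b), different summands see orthogonal components of $u$ and produce orthogonal results.
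\end{proof}

Writing $D_H$ for the horizontal part of $D$, we find in particular that
\begin{equation} \label{eq:sizes}
S,\ \beta,\ \beta^{-1},\ Q,\ \Tor = O(1), \qquad D\beta,\ \Omega,\ D_HS = O(\eps).
\end{equation}
Contractions between two different tensors are controlled by the Cauchy--Schwarz inequality. Traces over horizontal indices cost a factor that only depends on $m$. So the only operation that requires care is the trace of a single tensor over two vertical indices. We will compute all such traces explicitly.

\subsection{The curvature of the approximate solution}
Let $\Gamma = \bn - D$. In a $g_0$-orthonormal frame adapted to the splitting we write $\Gamma_pe_q = \Gamma^s_{pq}e_s$, and we reserve the index $a$ for vertical vectors. Set
\[ U(Y;\xi,\eta) = \tfrac12(D_Y\beta)(\xi,\eta) - \tfrac12\gamma(\Omega(\xi,\eta),Y) = O(\eps). \]
The Koszul formula gives
\begin{equation} \label{eq:Gamma}
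\begin{aligned}
\Gamma_YZ &= -\beta^{-1}S(\cdot)(Y,Z), & \Gamma_Y\xi &= S(\xi)Y + \beta^{-1}U(Y;\xi,\cdot), \\
\Gamma_\xi Y &= \beta^{-1}U(Y;\xi,\cdot), & \Gamma_\xi\eta &= -U(\cdot\,;\xi,\eta)^\sharp + \beta^{-1} * D_H\beta.
\end{aligned}
\end{equation}
Let $\Gamma^0$ consist of the two terms that contain $S$. By \eqref{eq:sizes},
\[ \Gamma^0 = O(1), \qquad \Gamma - \Gamma^0 = O(\eps), \qquad D_H\Gamma = O(\eps). \]
Since $\tr S = 0$, the vertical indices do not contribute to the traces
\begin{equation} \label{eq:traces}
\Gamma^p_{pr} = O(\eps), \qquad \tau := \bg^{pq}\Gamma_pe_q = O(\eps).
\end{equation}
Moreover, \eqref{eq:beta} and Lemma \ref{Lem:horizontal} give
\begin{equation} \label{eq:div}
\sum_a (D_aS)(\xi)e_a = 0, \qquad \sum_a (D_aU)(e_a;\cdot,\cdot) = \beta - Q.
\end{equation}
The curvature of $\bg$ is
\begin{equation} \label{eq:curv}
\bar R(e_p,e_q) = R^D(e_p,e_q) + D_p\Gamma_q - D_q\Gamma_p + [\Gamma_p,\Gamma_q] + \Gamma_{\Tor(e_p,e_q)}.
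\end{equation}
In particular, $\bar R = R^\gamma + O(1)$.

\begin{Proposition} \label{Prop:Ric}
We have $E := \Ric_{\bg} + \bg = O(\eps)$.
\end{Proposition}

\begin{proof}
We take the trace of \eqref{eq:curv} and use that $\Tor^s_{pq} = \Gamma^s_{qp} - \Gamma^s_{pq}$. This gives
\[ \overline{\Ric}_{qr} = (R^D)_{pqr}{}^p + D_p\Gamma^p_{qr} - D_q\Gamma^p_{pr} + \Gamma^p_{ps}\Gamma^s_{qr} - \Gamma^s_{pq}\Gamma^p_{sr}. \]
The third and fourth terms are $O(\eps)$ by \eqref{eq:traces}. Up to $O(\eps)$, we may restrict the second term to vertical $p$ and replace $\Gamma$ by $\Gamma^0$ in the last one. By \eqref{eq:Gamma} and \eqref{eq:div}, the first, second and last terms then have the following values, up to $O(\eps)$:
\[ \begin{array}{c|ccc}
(e_q,e_r) & (R^D)_{pqr}{}^p & D_p\Gamma^p_{qr} & -\Gamma^s_{pq}\Gamma^p_{sr} \\ \hline
(Y,Z) & -\gamma & 0 & 0 \\
(Y,\xi) & 0 & 0 & 0 \\
(\xi,\eta) & 0 & Q-\beta & -Q
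\end{array} \]
The rows add up to $-\gamma$, $0$ and $-\beta$. Since the Ricci tensor is symmetric, this covers all components.
\end{proof}

\subsection{The linearized equation}
From now on $\Delta$ denotes the connection Laplacian of $D$ over $(M,\bg)$, that is,
\[ \Delta u = \bg^{pq}D_pD_qu - D_\tau u. \]
On functions this is the Laplacian of $\bg$. We keep the symbol $\Ro$ for the action of $R^\gamma$, and we write
\[ \LL h = \bg^{pq}\bn_p\bn_qh + 2\bRo h. \]
A symmetric $2$-tensor $h$ has a vertical part $h_V$, a mixed part $h_M$ and a horizontal part $h_H$. Let $\psi(h)$ be the section $\xi \mapsto \langle S(\xi),h_V\rangle$ of $H^*$.

\begin{Proposition} \label{Prop:model}
Up to errors of norm at most $C\eps|h|_1$ we have
\begin{align*}
(\LL h)_V &= \Delta h_V + 2\Ro h_V - 2S(\beta^{-1}\psi(h)), \\
(\LL h)_M &= \Delta h_M - h_M + S * Dh_V, \\
(\LL h)_H &= \Delta h_H - 2h_H + S * Dh_M.
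\end{align*}
Here $|S * Dh_V| \leq C|Dh_V|$ and $|S * Dh_M| \leq C|Dh_M|$.
\end{Proposition}

\begin{proof}
For an endomorphism $A$, let $A \cdot h = h(A\cdot,\cdot) + h(\cdot,A\cdot)$. Then
\begin{equation} \label{eq:Laplace}
\begin{aligned}
\bg^{pq}\bn_p\bn_qh = \Delta h &- 2\bg^{pq}\Gamma_p \cdot D_qh \\
&- (\bg^{pq}D_p\Gamma_q - \Gamma_\tau) \cdot h + \bg^{pq}\Gamma_p \cdot (\Gamma_q \cdot h).
\end{aligned}
\end{equation}
In the second and the last term we may replace $\Gamma$ by $\Gamma^0$.

Consider the second term. If $\Gamma^0_a$ acts on a vertical argument of $D_ah$, then one vertical index of $S$ is contracted and the other is free. So this part is an error by Lemma \ref{Lem:count}(b). The action on a horizontal argument gives the terms $S * Dh_V$ and $S * Dh_M$.

Next, \eqref{eq:Gamma} and \eqref{eq:div} show that, up to $O(\eps)$, the endomorphism $\bg^{pq}D_p\Gamma_q - \Gamma_\tau$ vanishes on $V$ and equals $1 - \beta^{-1}Q$ on $H$. The endomorphism $\sum_a \Gamma^0_a\Gamma^0_a$ equals $-\beta^{-1}Q$ on $H$. Its restriction to $V$ and the coefficient of the cross term $\sum_a h(\Gamma^0_a\cdot,\Gamma^0_a\cdot)$ are both built from $\beta^{-1}$ and the tensor $\sum_a S(\cdot)e_a \otimes S(\cdot)e_a$. This tensor has type $(2,2)$, so both are $O(\eps)$. Hence, up to errors, the last two terms of \eqref{eq:Laplace} act as zero on each vertical argument of $h$, and as
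\[ -(1-\beta^{-1}Q) - \beta^{-1}Q = -1 \]
on each horizontal argument.

It remains to compute $\bRo h$. By \eqref{eq:curv} we have $\bar R(\cdot,\xi)\eta = \pm S(\eta)S(\xi) + O(\eps)$, which is $O(\eps)$ since $S(\eta)S(\xi)$ has type $(2,2)$. By the first Bianchi identity, all components of $\bar R$ with at least two horizontal indices are therefore $O(\eps)$. The components with exactly one horizontal index are given by a tensor of type $(3,1)$, up to $O(\eps)$. They produce an error by Lemma \ref{Lem:count}(b). For the vertical components the Gauss equation gives
\[ \bar R_{qarb} = R^\gamma_{qarb} - \beta^{\alpha\alpha'}\big( S(e_\alpha)_{qr}S(e_{\alpha'})_{ab} - S(e_\alpha)_{qb}S(e_{\alpha'})_{ar} \big), \]
where $\alpha,\alpha'$ are horizontal indices. After contraction with $h^{ab}$, the first two terms become $\Ro h_V - S(\beta^{-1}\psi(h))$. The third is an error by Lemma \ref{Lem:count}(b).
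\end{proof}

\begin{Lemma} \label{Lem:Sv}
For every section $v$ of $H$,
\begin{align*}
|(\Delta + 2\Ro)(S(v)) - S(\Delta v)| &\leq C\eps|v|_1, \\
|\Delta(\beta v) - \beta\Delta v - 2(\beta-Q)v| &\leq C\eps|v|_1.
\end{align*}
\end{Lemma}

\begin{proof}
We use the Leibniz rule. We have $(\Delta_V + 2\Ro)S = 0$, and $(\Delta - \Delta_V)S = O(\eps)$ by \eqref{eq:sizes} and \eqref{eq:traces}. The cross term $\bg^{pq}(D_pS)(D_qv)$ has norm at most $C\eps|Dv|$. This follows from Lemma \ref{Lem:count}(b) for vertical $p$ and from \eqref{eq:sizes} for horizontal $p$. The second estimate follows from \eqref{eq:beta} and $D\beta = O(\eps)$.
\end{proof}

\section{The main tools} \label{sec:tools}

\subsection{Derivative estimates}
We say that a linear operator $\mathcal R$ on tensors \emph{has order $j$} if $|D^l(\mathcal Ru)| \leq C_l|u|_{l+j}$ for all $l \geq 0$, with constants that do not depend on $k$.

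\begin{Lemma} \label{Lem:order}
The operators $\Ro$ and $\bRo$ have order $0$. The operator $\LL - \Delta$ and the antisymmetrization of $D^2$ have order $1$. The commutator $D\Delta - \Delta D$ has order $2$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem:count}, two kinds of contraction have order $0$: contraction with a tensor that is $O(1)$, and contraction with a tensor of type $(\mu,0)$ that has both a contracted and a free index. This proves the assertions about $\Ro$ and $\bRo$. The assertion about $\LL - \Delta$ then follows from \eqref{eq:Laplace}, whose coefficients were seen to be $O(1)$. The assertion about $D^2$ follows from the Ricci identity
\[ D_rD_pu - D_pD_ru = R^D(e_r,e_p)u - D_{\Tor(e_r,e_p)}u. \]

To compute $(D\Delta u - \Delta Du)_r$ we apply this identity twice. The terms that involve $D\bg^{-1}$ or $\tau$ have order at most $2$. The remaining terms are contractions of $u$, $Du$ or $D^2u$ with $R^D$, $DR^D$, $\Tor$ or $D\Tor$, where these coefficients may be traced once with $\bg^{pq}$. The curvature of $H$ is pulled back from $B$ and is harmless. Every other coefficient retains a vertical index after the trace, namely an index that is contracted with $u$ or one of its derivatives. So it is either $O(1)$ or of type $(\mu,0)$, and in the latter case its index $r$ is free.
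\end{proof}

\begin{Lemma} \label{Lem:Bernstein}
Let $\mathcal A = \Delta + A^{pq}D_pD_q$, where $A$ is a time-dependent symmetric tensor with $\bg^{-1} + A \geq \frac12\bg^{-1}$. Let $\alpha \geq 0$ be a constant and let $u$ be a tensor on $M \times [0,T]$ with
\[ |(\partial_t - \mathcal A)D^lu| \leq C_0(|u|_{l+1} + \alpha) \qquad \text{for } 0 \leq l \leq l_0. \]
Then the following holds with a constant $C = C(C_0,l_0)$.
\begin{enumerate}[label=(\alph*)]
\item $(\partial_t - \mathcal A)|u|^2 \leq C(|u|^2 + \alpha^2)$.
\item At any time $t \geq 1$ we have $|u|_{l_0} \leq C(\sup_{M \times [t-1,t]}|u| + \alpha)$.
\item If $u(0) = 0$, then at any time $t$ we have $|u|_{l_0} \leq C(\sup_{M \times [0,t]}|u| + \alpha)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $D$ preserves the norm, we have
\[ (\partial_t - \mathcal A)|D^lu|^2 \leq -c|D^{l+1}u|^2 + C(|u|_l^2 + \alpha^2). \]
This includes (a). Let $\chi$ be the function that grows linearly from $0$ to $1$ on $[t-1,t]$ in case (b), and let $\chi = 1$ in case (c). For a small $\kappa = \kappa(C_0,l_0) > 0$, the function $\Phi = \sum_{l \leq l_0}(\kappa\chi)^l|D^lu|^2$ satisfies
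\[ (\partial_t - \mathcal A)\Phi \leq -\Phi + C(|u|^2 + \alpha^2). \]
Now apply the maximum principle.
\end{proof}

\subsection{Vertical tensors}
The next lemma is the place where we use Definition \ref{Def:complete} and the symmetry between the factors. We write $C_T$ for constants that may also depend on $T$.

\begin{Lemma} \label{Lem:vertical}
Let $z$ be an invariant, vertical, symmetric $2$-tensor on $M \times [0,T]$, $T \geq 2$, with
\[ \partial_tz = \Delta z + 2\Ro z, \qquad |z(0)| \leq 1. \]
Then there is a section $v$ of $H$ over $M \times [2,T]$ such that
\begin{gather*}
|z - S(v)| \leq Ce^{-ct} + C_T\eps, \qquad |\partial_tv - \Delta v| \leq C_T\eps, \\
|v(2)| \leq C, \qquad |v|_1 \leq C_T.
\end{gather*}
\end{Lemma}

\begin{proof}
Let $z_{ij}$ be the component of $z$ in $V_i^* \otimes V_j^*$. Each $z_{ij}$ solves the equation by itself, and $\Ro z_{ij} = 0$ for $i \neq j$.

\begin{Claim1}
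At time $1$ we have $|z_{11}| \leq C\eps$ and $|z_{12}| \leq C\eps^2$.
\end{Claim1}

\begin{proof}
Let $f_{ij} = |z_{ij}(0)|$. By Kato's inequality, $|z_{ij}(1)| \leq CP_1f_{ij}$. Fix a point $x \in M$ and indices $i \neq j$. There is a permutation $\sigma$ of at most four of the factors such that $P_1f_{12}(x) = P_1f_{ij}(\sigma x)$. The points $x$ and $\sigma x$ lie in the same fiber and differ in at most four coordinates, so $\dist(x,\sigma x) \leq C$. By Proposition \ref{Prop:Ric} we have $\Ric_{\bg} \geq -2$. So Proposition \ref{Prop:Wang} gives
\[ (P_1f_{12}(x))^2 \leq CP_1(f_{ij}^2)(x). \]
We sum over the $k(k-1)$ pairs $(i,j)$ and use that $\sum f_{ij}^2 \leq 1$. This proves the bound on $z_{12}$. The bound on $z_{11}$ follows in the same way by summing over the $k$ diagonal components.
\end{proof}

Let $u$ denote either $\eps^{-1}z_{11}$ or $\eps^{-2}z_{12}$. By Claim 1 and the maximum principle, $|u| \leq Ce^{Ct}$ for $t \geq 1$. So Lemmas \ref{Lem:order} and \ref{Lem:Bernstein}(b) give
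\begin{equation} \label{eq:ubounds}
|u|_l \leq C_{l,T} \qquad \text{on } M \times [2,T] \text{ for all } l.
\end{equation}

We now regard $u$ as a $G \times G$-invariant tensor in the variables $(y_1,y_2) \in X_b \times X_b$, with parameters $b$ and $y_3, \ldots, y_k$. Consider the operator
\[ L' = -\Delta_1 - \Delta_2 - 2\Ro \]
on such tensors. It does not depend on $k$, and it is non-negative by Definition \ref{Def:complete}. In the case of $z_{11}$, its kernel consists of the tensors $S_1(v)$, $v \in T_bB$. In the case of $z_{12}$ its kernel is trivial, because $X_b$ has negative Ricci curvature and hence no non-zero parallel $1$-forms. In both cases the dimension of the kernel does not depend on $b$. So the $L^2$-projection $\Pi$ onto the kernel is smooth in $b$, and $L'$ has a uniform spectral gap. Hence the operators $\mathcal E_s = e^{-sL'}(1-\Pi)$ have norm at most $Ce^{-cs}$ on $C^0$.

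In the case of $z_{11}$, we define $v$ by $\Pi z_{11} = S_1(v)$. This section does not depend on $y_1$ and $y_2$. The $L^2$-norm of $\eps^{-1}S_1(v)$ over $X_b$ is comparable to $|v|$. So $v$ is obtained by integrating $u$ over $X_b \times X_b$ against a smooth kernel that is bounded, with all its derivatives, independently of $k$. It follows that $|v(2)| \leq C$ and $|v|_2 \leq C_T$.

\begin{Claim2}
For $t \in [2,T]$ we have $|(1-\Pi)u| \leq Ce^{-ct} + C_T\eps$ and $|\partial_tv - \Delta v| \leq C_T\eps$.
\end{Claim2}

\begin{proof}
Let $\beta' = \varphi_3 + \ldots + \varphi_k$ and
\[ \Delta' = \Delta_3 + \ldots + \Delta_k + (\beta')^{\alpha\alpha'}D_\alpha D_{\alpha'}, \]
where $\alpha,\alpha'$ are horizontal indices. Since $|\beta - \beta'| \leq C\eps^2$ and $\tau = O(\eps)$, we obtain from \eqref{eq:ubounds} that
\[ |\partial_tu + L'u - \Delta'u| \leq C_T\eps. \]
The operators $\Delta_3, \ldots, \Delta_k$ and multiplication by $(\beta')^{\alpha\alpha'}$ commute with $\mathcal E_s$. The commutator of $\mathcal E_s$ with a horizontal derivative is the covariant derivative of the family $\mathcal E_s$ over $B$. This is an operator on $X_b \times X_b$ which does not depend on $k$. By standard parabolic theory on $X_b \times X_b$, the first and second covariant derivatives of $\mathcal E_s$ are bounded from $C^l$ to $C^0$ for some fixed $l$, uniformly for $0 \leq s \leq T$. A horizontal unit vector projects to a vector of $\beta_0$-length $\eps$. So \eqref{eq:ubounds} implies
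\[ |\Delta'\mathcal E_su - \mathcal E_s\Delta'u| \leq C_T\eps. \]

Fix $t_1 \in [2,T]$ and set $f(t) = \mathcal E_{t_1-t}u(t)$. Then $|\partial_tf - \Delta'f| \leq C_T\eps$. The operator $\Delta'$ is degenerate elliptic and $D$ preserves the norm. So the maximum principle gives
\[ \sup|f(t_1)| \leq \sup|\mathcal E_{t_1-2}u(2)| + C_T\eps \leq Ce^{-ct_1} + C_T\eps. \]
This is the first assertion. The operator $u \mapsto v$ annihilates $L'u$. So the same computation of commutators gives $|\partial_tv - \Delta'v| \leq C_T\eps$. Finally, $\Delta_1v = \Delta_2v = 0$, and hence $|\Delta v - \Delta'v| \leq C_T\eps$.
\end{proof}

Write $\rho = e^{-ct} + C_T\eps$. By Claim 2 and invariance,
\[ |z_{11} - S_1(v)| \leq C\eps\rho, \qquad |z_{ij}| \leq C\eps^2\rho \quad \text{for all } i \neq j. \]
The section $v$ is invariant under the transposition of the first two factors. So we also have $|z_{22} - S_2(v)| \leq C\eps\rho$. To treat the other factors, let $S_1(v')$ be the projection of $z_{11}$ onto the kernel of $L$ in the variable $y_1$ alone. Then $|v - v'| \leq C\rho$, and thus $|z_{22} - S_2(v')| \leq C\eps\rho$. The section $v'$ is invariant under all permutations that fix the first factor. Therefore
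\[ |z_{jj} - S_j(v)| \leq |z_{jj} - S_j(v')| + C\eps\rho \leq C\eps\rho \]
for all $j \geq 2$. Summing the squares of all components gives $|z - S(v)| \leq C\rho$.
\end{proof}

\subsection{Decay for the linearized equation}

\begin{Proposition} \label{Prop:decay}
For every $K < \infty$ there are $T < \infty$ and $\eta > 0$ such that the following holds if $\eps \leq \eta$. Let $u$ be an invariant symmetric $2$-tensor on $M \times [0,T]$ with
\[ |u| \leq 1, \qquad |Du| \leq K, \qquad |\partial_tu - \LL u| \leq \eta. \]
Then $|u(T)| \leq \frac12$.
\end{Proposition}

\begin{proof}
In this proof constants may depend on $K$. We write $o(1)$ for any term of norm at most $C_T\eta$, and we choose $T \geq 2$ and then $\eta$ at the end.

We first estimate $u_V$. Let $\psi = \psi(u)$, so that $|\psi|_1 \leq C$. Let $z$ be the solution of Lemma \ref{Lem:vertical} with $z(0) = u_V(0)$, and let $v$ be the corresponding section. Let $w$ be the section of $H$ that solves
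\[ \partial_tw = \Delta w - 2\beta^{-1}\psi, \qquad w(0) = 0. \]
Then $|w| \leq Ct$, and $|w|_1 \leq C_T$ by Lemmas \ref{Lem:order} and \ref{Lem:Bernstein}(c). By Proposition \ref{Prop:model} and Lemma \ref{Lem:Sv},
\[ (\partial_t - \Delta - 2\Ro)(u_V - z - S(w)) = o(1). \]
This difference vanishes at time $0$, so it is $o(1)$ by the maximum principle. Hence for $t \geq 2$,
\begin{equation} \label{eq:uV}
|u_V - S(v+w)| + |\psi - Q(v+w)| \leq Ce^{-ct} + o(1).
\end{equation}
Set $\theta = \beta(v+w)$. By Lemmas \ref{Lem:Sv} and \ref{Lem:vertical},
\[ (\partial_t - \Delta)\theta = -2\psi - 2(\beta-Q)(v+w) + o(1). \]
Together with \eqref{eq:uV}, this gives
\[ |(\partial_t - \Delta)\theta + 2\theta| \leq Ce^{-ct} + o(1). \]
We have $|\theta(2)| \leq C$, and we may assume that $c < \frac12$. So the maximum principle yields $|\theta| \leq Ce^{-ct} + o(1)$. By \eqref{eq:uV}, and since $|u| \leq 1$ on $[0,2]$,
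\begin{equation} \label{eq:uVdecay}
|u_V| \leq Ce^{-ct} + o(1) \qquad \text{on } M \times [0,T].
\end{equation}

For the other components, Proposition \ref{Prop:model} gives
\begin{align*}
(\partial_t - \Delta)|u_V|^2 &\leq -c|Du_V|^2 + C|u_V|^2 + o(1), \\
(\partial_t - \Delta)|u_M|^2 &\leq -c|Du_M|^2 - \tfrac32|u_M|^2 + C|Du_V|^2 + o(1), \\
(\partial_t - \Delta)|u_H|^2 &\leq -|u_H|^2 + C|Du_M|^2 + o(1).
\end{align*}
So for a large constant $\Lambda$ the function $\Phi = |u_H|^2 + \Lambda|u_M|^2 + \Lambda^2|u_V|^2$ satisfies
\[ (\partial_t - \Delta)\Phi \leq -\Phi + C|u_V|^2 + o(1). \]
By \eqref{eq:uVdecay} we obtain $|u(T)|^2 \leq Ce^{-cT} + C_T\eta$, where $C$ does not depend on $T$. This is at most $\frac14$ if we first choose $T$ large and then $\eta$ small.
\end{proof}

\section{Preparations for the main argument} \label{sec:prep}
In this section $B$ is a closed manifold of dimension $m \geq 1$. The notation of sections \ref{sec:geometry} and \ref{sec:tools} is not in use here.

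\subsection{An algebraic model}
We need a version of Nash's theorem with rational coefficients.

\begin{Lemma} \label{Lem:Nash}
There are a polynomial map $f : \IR^r \to \IR^{r'}$ with rational coefficients and an embedding $B \subset \IR^r$ such that $f(b) = 0$ and $\ker df_b = T_bB$ for all $b \in B$.
\end{Lemma}

\begin{proof}
Embed $B$ into some $\IR^{r_0}$. On a compact tubular neighborhood, let $v_0(x)$ be the difference between $x$ and its nearest point in $B$. Let $P_0(x)$ be the orthogonal projection onto the normal space at this nearest point. Approximate $v_0$ and $P_0$ in $C^1$ by polynomial maps $v$ and $A$ with rational coefficients, where $A(x)$ is symmetric. Let $P(x)$ be the spectral projection of $A(x)$ for the eigenvalues near $1$.

The section $P_0Pv$ of the bundle $\operatorname{im}P_0$ is $C^1$-close to $v_0$. So it vanishes transversally, along a submanifold $B'$ that is diffeomorphic to $B$. Since $P_0$ is injective on the image of $P$, we have $Pv = 0$ on $B'$. We embed $B'$ by $x \mapsto (x,P(x))$ into the space of pairs $(x,P)$ with $P$ symmetric, and we set
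\[ f(x,P) = \big( P^2 - P,\ PA(x) - A(x)P,\ Pv(x) \big). \]
Then $f$ vanishes on the image. Let $(\dot x,\dot P)$ lie in the kernel of $df$ at a point of the image. By the first two equations, $\dot P - dP(\dot x)$ interchanges the image and the kernel of $P(x)$ and commutes with $A(x)$. The spectra of $A(x)$ on these two spaces are disjoint, so $\dot P = dP(\dot x)$. The third equation then says that $\dot x$ is tangent to $B'$.
\end{proof}

\subsection{Line arrangements}
Consider finitely many distinct lines $\ell_1, \ldots, \ell_n$ in $\IC\IP^2$. We use the same letters for linear forms on $\IC^3$ that define them. A \emph{multiple point} is a point that lies on at least three of the lines. A \emph{first order deformation} assigns to each line a holomorphic section of its normal bundle and to each multiple point a tangent vector, such that these agree in the normal space whenever the point lies on the line. In other words, it is an extension of the lines and multiple points to the ring $\IC[\delta]/(\delta^2)$ that preserves their incidences. Let $\Def$ be the space of first order deformations, modulo those that are induced by holomorphic vector fields on $\IC\IP^2$.

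\begin{Proposition} \label{Prop:arr}
There are real linear forms $\ell_1(b), \ldots, \ell_n(b)$, which depend smoothly on $b \in B$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The lines are distinct, and the set of concurrent triples does not depend on $b$.
\item Every point lies on fewer than $\frac23n$ of the lines. Every line meets the others in at least three distinct points.
\item For all $b$, differentiation of the family gives an isomorphism from $T_bB \otimes \IC$ onto $\Def$.
\item There are smooth functions $\ell_i(b,s) : \IC^3 \setminus \{0\} \to \IC$, complex homogeneous of degree $1$ and smooth in $(b,s) \in B \times [0,1]$, such that $\ell_i(b,0) = \ell_i(b)$ and such that $\ell_i(b,1)$ does not depend on $b$. They vanish transversally, and their zero sets in $\IC\IP^2$ meet only in transverse double points and in multiple points. The multiple points move smoothly with $(b,s)$, and each lies on a fixed collection of the zero sets. Near them all functions $\ell_i(b,s)$ are complex linear and define distinct lines.
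\end{enumerate}
\end{Proposition}

\begin{proof}
Let $f$ be as in Lemma \ref{Lem:Nash}, of degree $e \geq 1$.

\medskip
\textit{Encoding the equations.} Let $W$ be the set of tuples $w = (x,q_1,q_2,q_3,q_4)$, where $x \in \IR^r$ and the $q_i : \IR^r \to \IR^{r'}$ are polynomial maps of degree at most $e$ with
\[ q_1(x) + q_2(x) + q_3(x) + q_4(x) = 0. \]
Let $W_0 \subset W$ be the linear space on which $q_1 + \ldots + q_4$ is the zero polynomial. We call the following functions on $W$ \emph{values}:
\begin{enumerate}[label=$-$]
\item the constant $0$ and the monomials $x^\alpha$ with $0 \leq |\alpha| \leq e$,
\item the coefficients $a$ of the components of the $q_i$,
\item the terms $ax^\alpha$ of each component of each $q_i(x)$, and their partial sums in a fixed order,
\item the components of the partial sums $q_1(x) + \ldots + q_i(x)$.
\end{enumerate}
Values that agree as functions on $W$ are identified. Every value is obtained from $0$, $1$, the coordinates of $x$ and the coefficients by successive additions and multiplications of values.

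\begin{Claim}
If a polynomial in three values vanishes on $W_0$, then it vanishes on $W$.
\end{Claim}

\begin{proof}
Every value is determined by $x$, by the four vectors $q_i(x)$, and by at most one of the polynomials $q_i$. So there is an index $i$ such that none of the three values depends on $q_i$ except through $q_i(x)$. Given a point of $W$, replace $q_i$ by $-\sum_{j \neq i}q_j$. This does not change $q_i(x)$, and hence does not change the three values. The new point lies in $W_0$.
\end{proof}

Let $(u,v)$ be affine coordinates on the plane. For $w \in W$, let $\mathcal A(w)$ consist of the line at infinity and of the lines
\[ u = c, \qquad v = c, \qquad u + v = c, \qquad v = cu, \]
where $c$ runs through all values. The line $v = 0$ is counted once. We call these the \emph{old} lines. The coincidence of two old lines and the concurrency of three are each expressed by the vanishing of a polynomial in at most three values. By the Claim, there is a rational point $w_0 = (x_0,q^0_1,\ldots,q^0_4) \in W_0$ at which each of these finitely many polynomials is non-zero, unless it vanishes on all of $W$. So for all $w$ in a neighborhood $\mathcal U \subset W$ of $w_0$, the old lines are distinct and have the same concurrent triples.

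For a small rational $\lambda > 0$ and $b \in B \subset \IR^r$ we define $w(b) \in W$ by
\begin{equation} \label{eq:wb}
x = x_0 + \lambda b, \qquad q_i = q_i^0 \ \ (i \leq 3), \qquad q_4 = q_4^0 + \lambda^{e+1}f\big(\lambda^{-1}(\,\cdot - x_0)\big).
\end{equation}
Then $w(b) \to w_0$ uniformly as $\lambda \to 0$. The coefficients of $w(b)$ are rational and do not depend on $b$.

\medskip
\textit{Fixing the coefficients.} We now add lines that prevent the coefficients from moving. Let $p_1(w), \ldots, p_\nu(w)$ be the following intersection points of old lines: the points $(0,0)$ and $(1,1)$, the points at infinity of the two axes, and the points $(a,0)$ for all coefficients $a$.

Choose a rational line $\Lambda$ that contains no intersection point of $\mathcal A(w_0)$. On it choose three rational points $p_{\nu+1}, p_{\nu+2}, p_{\nu+3}$ that lie on no line of $\mathcal A(w_0)$. Consider the finite set that consists of these three points and of all intersection points of $\mathcal A(w_0) \cup \{\Lambda\}$. Choose a rational point $O$ that lies on no line joining two points of this set. We call the lines from $O$ to the points $p_j(w_0)$, $1 \leq j \leq \nu+3$, \emph{rays}. The rays are distinct. The $j$th ray contains no point of the finite set other than $p_j(w_0)$, and $O$ lies neither on $\Lambda$ nor on an old line. Fix small, disjoint balls $N_j$ around the points $p_j(w_0)$, such that the closure of $N_j$ meets only those old lines and rays that pass through its center, and meets $\Lambda$ only if $j > \nu$.

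Choose rational affine coordinates $(u',v')$ on the complement of $\Lambda$ in which $O$ is the origin and the last three rays are $u' = 0$, $v' = 0$ and $u' + v' = 0$. Let $\kappa > 0$ be small. We shrink $\mathcal U$ and then fix $\lambda$ so small that $w(B) \subset \mathcal U$. The points $p_j = p_j(w(b))$ are rational and do not depend on $b$. The \emph{new} lines are the following.
\begin{enumerate}[label=$-$]
\item The line $\Lambda$.
\item For each $j \leq \nu$, two distinct rational lines through $p_j$ that meet the disk of radius $\kappa/4$ around $O$.
\item The \emph{grid} lines $u' = i/N$, $v' = i/N$ and $u' + v' = i/N$, for all integers $|i| \leq \kappa N$.
\end{enumerate}
Here $N$ is chosen last. We take it so divisible that each line in the second item contains two points $(i/N,i'/N)$ with $|i|,|i'| \leq \kappa N/2$. The arrangement for $b \in B$ consists of $\mathcal A(w(b))$ and the new lines.

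Every new line other than $\Lambda$ passes through one of the points $p_j$. It is arbitrarily close to the $j$th ray if $\kappa$ and $\mathcal U$ are small, regardless of the choice of $N$. So this line contains no intersection point of old lines except $p_j$. Two new lines meet at one of the $p_j$, near $O$, or near a point where a ray with $j \leq \nu$ crosses $\Lambda$. No old line comes close to the points of the last two kinds. Hence old and new lines are concurrent only at $p_1, \ldots, p_\nu$. This proves (a). If $N$ is large, then the three pencils of grid lines, which have equal size, make up almost all of the arrangement. This gives (b).

\medskip
\textit{Proof of (c).} Consider a first order deformation. After applying a projective transformation over $\IC[\delta]/(\delta^2)$, we may assume that $p_{\nu+1}, p_{\nu+2}, p_{\nu+3}$ do not move. The grid lines then become $u' = \alpha_i$, $v' = \alpha'_i$ and $u' + v' = \alpha''_i$. We have $\alpha_i + \alpha'_{i'} = \alpha''_{i+i'}$ whenever all three indices are in range. Using translations and dilations, we arrange that $\alpha_0 = \alpha'_0 = 0$ and $\alpha_1 = 1/N$. Then $\alpha_i = \alpha'_i = \alpha''_i = i/N$ for all $i$. So the grid does not move. Therefore no new line moves, and neither does any of the points $p_j$.

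In particular, the line at infinity and the lines $u = 0$, $v = 0$, $u = 1$, $v = 1$ do not move. The same then holds for $u + v = 1$. So each deformed old line has the same form as before, with a deformed parameter $c$. The incidences at $(c,0)$, $(0,c)$ and $(1,c)$ show that the four lines of a value $c$ have the same deformed parameter. A relation $c_1 + c_2 = c_3$ between values is preserved, since the lines $u = c_1$, $v = c_2$, $u + v = c_3$ are concurrent. A relation $c_1c_2 = c_3$ is preserved, since the lines $u = c_1$, $v = c_2u$, $v = c_3$ are concurrent. The coefficients do not move, because the points $(a,0)$ do not.

So the deformation is determined by the variation $\dot x$ of $x$, and $\dot x$ lies in the kernel of the differential of $q_1 + \ldots + q_4$. By \eqref{eq:wb} and Lemma \ref{Lem:Nash}, this kernel is $T_bB \otimes \IC$. Thus the map in (c) is surjective. It is also injective, since a holomorphic vector field that preserves all new lines is zero.

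\medskip
\textit{Proof of (d).} Fix $b_0 \in B$. Define $w(b,s) \in W$ as in \eqref{eq:wb}, but with
\[ x = x_0 + \lambda((1-s)b + sb_0), \]
and with the constant terms of $q_4$ changed so that the equation of $W$ holds. No change is needed for $s = 0$ and $s = 1$. We may assume that $\lambda$ was chosen so small that $w(b,s) \in \mathcal U$. As old lines we take those of $\mathcal A(w(b,s))$.

Some of the points $(a,0)$ are now displaced, by vectors of size $O(\lambda)$. Use fixed cutoff functions in the corresponding balls $N_j \subset \IC^2$ to define a diffeomorphism $\Psi_{b,s}$ that translates a neighborhood of $p_j$ to a neighborhood of $p_j(w(b,s))$ and is the identity outside these balls. It is $O(\lambda)$-close to the identity in $C^1$, and it equals the identity if there is no displacement. Compose the affine equations of all new lines with $\Psi_{b,s}^{-1}$ and homogenize.

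The incidences among the new curves are unchanged. Outside the balls $N_j$, the proof of (a) still applies. Inside a ball in which $\Psi_{b,s}$ is not the identity, the two new curves pass through $p_j(w(b,s))$ and are complex lines near this point. They are $C^1$-close to the $j$th ray. The old lines that meet $N_j$ pass through the same point and are transverse to this ray. So within $N_j$ they meet the new curves only at this point. This proves (d).
\end{proof}

\subsection{The associated surfaces}
Let $\ell_i(b)$ be as in Proposition \ref{Prop:arr} and let $d \geq 2$. Consider
\begin{equation} \label{eq:cover}
\big\{ (z,y) \in (\IC^3 \setminus \{0\}) \times \IC^n \; : \; y_i^d = \ell_i(b)(z) \text{ for all } i \big\} \big/ \IC^*,
\end{equation}
where $t \in \IC^*$ acts by $(t^dz,ty)$. This surface is smooth except over the multiple points. At those points it is a cone over a smooth curve. Let $X_b$ be the result of blowing up the vertices of these cones.

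Let $Y_b$ be the blow-up of $\IC\IP^2$ at the multiple points $p$, with exceptional curves $E_p$. Let $\mathcal D_b \subset Y_b$ be the normal crossing divisor that consists of the $E_p$ and the strict transforms $\tilde\ell_i$ of the lines. We recall the following from \cite{Hir}. The surface $X_b$ is smooth and connected. It is a Galois cover of $Y_b$ whose group $G_0 \cong (\IZ/d)^{n-1}$ multiplies the $y_i$ by roots of unity. This cover is branched exactly along $\mathcal D_b$, and locally it is given by taking $d$th roots of the equations of the components of $\mathcal D_b$.

\begin{Lemma} \label{Lem:surfaces}
For large $d$ the following holds.
\begin{enumerate}[label=(\alph*)]
\item The $X_b$ are the fibers of a smooth family of complex surfaces $X \to B$, which is trivial as a smooth bundle.
\item The canonical bundle of $X_b$ is ample.
\item We have $\dim_{\IC}H^1(X_b,T_{X_b})^{G_0} = m$, and the Kodaira--Spencer map of the family is injective on $T_bB$.
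\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), carry out the construction \eqref{eq:cover} with the functions $\ell_i(b,s)$ of Proposition \ref{Prop:arr}(d). Away from the multiple points, at most two of these functions vanish, and they do so transversally. So there the equations $y_i^d = \ell_i(b,s)(z)$ define a submersion over $B \times [0,1]$. Near a multiple point we obtain a smooth family of complex cones over smooth curves. The blow-ups of these cones are the tautological line bundles over the curves. So we obtain a proper submersion over $B \times [0,1]$, which is a fiber bundle by Ehresmann's theorem. Its restriction to $s = 0$ is $X$, and its restriction to $s = 1$ is a product.

We now drop the index $b$. The canonical class of $X$ is the pull-back of $K_Y + (1-\frac1d)\mathcal D$. If $m_p$ is the number of lines through $p$, then we have the numerical equivalence
\[ K_Y + \mathcal D \equiv \sum_i \Big( 1 - \frac3n \Big)\tilde\ell_i + \sum_p \Big( 2 - \frac{3m_p}{n} \Big)E_p. \]
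By Proposition \ref{Prop:arr}(b), all coefficients are positive. Moreover, each component of $\mathcal D$ is a rational curve that meets the others in at least three points. So $K_Y + \mathcal D$ has positive degree on it, by adjunction. Both properties persist for $K_Y + (1-\frac1d)\mathcal D$ if $d$ is large. Every other curve in $Y$ meets $\mathcal D$. So (b) follows from the Nakai--Moishezon criterion.

For (c), the local form of the cover shows that the sheaf of $G_0$-invariant vector fields on $X$ is $T_Y(-\log\mathcal D)$ (see also \cite{Par}). So $H^1(X,T_X)^{G_0} = H^1(Y,T_Y(-\log\mathcal D))$. Consider the exact sequence
\[ 0 \longrightarrow T_Y(-\log\mathcal D) \longrightarrow T_Y\big(-\log{\textstyle\sum_p} E_p\big) \longrightarrow \bigoplus_i N_{\tilde\ell_i} \longrightarrow 0. \]
The direct images of the last two terms in $\IC\IP^2$ are the sheaves of sections of $T_{\IC\IP^2}$ and of the $N_{\ell_i}$ that vanish at the multiple points. The higher direct images vanish. The bundles $T_{\IC\IP^2}$ and $N_{\ell_i}$ have no higher cohomology. Hence the cohomology of $T_Y(-\log\mathcal D)$ is that of the complex
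\[ H^0(T_{\IC\IP^2}) \longrightarrow \bigoplus_p T_p\IC\IP^2 \oplus \bigoplus_i H^0(N_{\ell_i}) \longrightarrow \bigoplus_{p \in \ell_i} N_{\ell_i,p}. \]
Its first cohomology is $\Def$, which has dimension $m$ by Proposition \ref{Prop:arr}(c).

Finally, suppose that the first order deformation of $X$ in a direction $v \in T_bB$ is trivial. By averaging, it has a $G_0$-equivariant trivialization. This trivialization descends to the pair $(Y,\mathcal D)$ and then to $\IC\IP^2$ with its lines. So $v$ is mapped to zero in $\Def$, and hence $v = 0$.
\end{proof}

\section{The main argument} \label{sec:main}

\subsection{The long-time behavior of the flow}
We return to the notation of sections \ref{sec:geometry} and \ref{sec:tools}.

\begin{proof}[Proof of Theorem \ref{Thm:flow}]
Let $W$ be as in Proposition \ref{Prop:Shi} and consider the normalized Ricci--DeTurck flow
\begin{equation} \label{eq:RDT}
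\partial_tg = -2\Ric_g - 2g + \Lie_Wg, \qquad g(0) = \bg.
\end{equation}
By uniqueness, $h = g - \bg$ is invariant. Set $\hat h = g^{-1} - \bg^{-1}$. We move indices with $\bg$, so that $\hat h + h = hg^{-1}h$. Inserting $\Ric_{\bg} = -\bg + E$ into Proposition \ref{Prop:Shi} gives
\[ \partial_th = \LL h + \hat h^{pq}\bn_p\bn_qh - 2E + \mathcal N. \]
Here $\mathcal N$ is a linear combination, with numerical coefficients, of the matrix products $Eh$ and $h(\bRo\hat h)$ and their transposes, of $\bRo(hg^{-1}h)$, and of the five gradient terms of Proposition \ref{Prop:Shi}.

None of these terms contains a trace of a single factor $h$ or $\bn h$. So the Cauchy--Schwarz inequality, Proposition \ref{Prop:Ric} and Lemma \ref{Lem:order} give a constant $\delta_0 > 0$, independent of $k$, with the following property. As long as $|h|_2 \leq \delta_0$, we have $g^{-1} \geq \frac12\bg^{-1}$ and
\begin{equation} \label{eq:nonlin1}
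|\partial_th - \LL h| \leq C(\eps + |h|_2^2).
\end{equation}
Moreover, with $\mathcal A = \Delta + \hat h^{pq}D_pD_q$ we have
\begin{equation} \label{eq:nonlin2}
|(\partial_t - \mathcal A)D^lh| \leq C(|h|_{l+1} + \eps) \qquad \text{for } l = 0,1,2.
\end{equation}
To see \eqref{eq:nonlin2}, observe that $(\partial_t - \mathcal A)h$ involves at most first derivatives of $h$. Observe also that $|D^l\hat h| \leq C|h|_l$ for $l \leq 2$. Therefore the commutator $[D^l,\mathcal A]h$ has norm at most $C|h|_{l+1}$ for $l \leq 2$, by Lemma \ref{Lem:order}.

Set $\delta = \eps^{1/2}$. Consider a time-interval $[0,t_*]$ on which $|h| \leq \delta$ and $|h|_2 \leq \delta_0$. By \eqref{eq:nonlin2} and Lemma \ref{Lem:Bernstein}(c), there is a constant $K$, independent of $k$ and $t_*$, such that
\begin{equation} \label{eq:C2}
|h|_2 \leq K\delta \qquad \text{on } M \times [0,t_*].
\end{equation}
For large $k$ this is less than $\delta_0$. Let $T$ and $\eta$ be the constants of Proposition \ref{Prop:decay} for this $K$.

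We claim that $|h(t_*)| \leq \frac12\delta$ if $k$ is large. If $t_* \leq T$, then Lemma \ref{Lem:Bernstein}(a) and the maximum principle give $|h(t_*)| \leq C_T\eps \leq \frac12\delta$. If $t_* > T$, then consider $u = \delta^{-1}h$ on $[t_*-T,t_*]$. By \eqref{eq:nonlin1} and \eqref{eq:C2},
\[ |u| \leq 1, \qquad |Du| \leq K, \qquad |\partial_tu - \LL u| \leq C\delta. \]
For large $k$ we have $C\delta \leq \eta$ and $\eps \leq \eta$. So the claim follows from Proposition \ref{Prop:decay}.

Now fix such a $k$. By continuity, the bounds $|h| \leq \delta$ and \eqref{eq:C2} hold as long as the flow exists. By standard parabolic theory on the fixed closed manifold $M$, the flow therefore exists for all time, and all derivatives of $g(t)$ are uniformly bounded. The Ricci flow starting from $\bg$ is given by $(1+2t)\,g(\frac12\log(1+2t))$, up to diffeomorphisms. So it exists for all time and obeys the asserted curvature bound.

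It remains to identify the limits, for which we follow \cite{Ham}. Let $n = \dim M$ and $\sigma = \scal_g + n$. Along \eqref{eq:RDT} we have
\[ \partial_t\sigma = \Delta_g\sigma + W(\sigma) + 2|{\Ric_g + g}|^2 - 2\sigma, \qquad \frac{d}{dt}\vol_g M = -\int_M \sigma \, d{\vol_g}. \]
The first equation gives $\sigma \geq -C_ke^{-2t}$. The volume is bounded, so the second equation shows that $|\sigma|$ is integrable over $M \times [0,\infty)$. For any $t_j \to \infty$, a subsequence of the flows $g(t_j + \cdot)$ converges smoothly on $M \times [0,1]$ to a solution of the equation in \eqref{eq:RDT} with $\sigma \equiv 0$. By the first equation, this limit satisfies $\Ric = -g$.
\end{proof}

\subsection{The final argument}

\begin{proof}[Proof of Theorem \ref{Thm:families}]
Let $X \to B$ be the family of Lemma \ref{Lem:surfaces}, and equip its fibers with the metrics $\gamma_b$ of Proposition \ref{Prop:KE}(a). The forms $\ell_i(b)$ are real. So $(z,y) \mapsto (\bar z,\bar y)$ induces an antiholomorphic involution $\iota$ of every fiber, which normalizes $G_0$. Let $G$ be the finite group generated by $G_0$ and $\iota$. It acts by isometries, so we obtain an Einstein family. The operator $L$ is non-negative by Proposition \ref{Prop:KE}(b).

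By Proposition \ref{Prop:KE}(b) and Lemma \ref{Lem:surfaces}(c), the $G_0$-invariant part of $\ker L$ has real dimension at most $2m$. On this space, $\iota$ anticommutes with the complex structure $h \mapsto h(J\cdot,\cdot)$. So the $G$-invariant part of $\ker L$ has dimension at most $m$. It therefore suffices to show that $S$ is injective.

Suppose that $S(v) = 0$ for some $v \in T_bB$, and identify nearby fibers with $X_b$ by horizontal transport in the direction $v$. Then the metric and its Levi-Civita connection are constant to first order. So the variation $\dot J$ of the complex structure is parallel. It is also skew-adjoint and anticommutes with $J$, so it defines a parallel $(2,0)$-form. The canonical bundle of the surface $X_b$ is not trivial, so this form vanishes. Hence the Kodaira--Spencer class of $v$ is zero, and $v = 0$ by Lemma \ref{Lem:surfaces}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
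If $\dim B = 0$, then we can take any surface with ample canonical bundle. Otherwise, let $X \to B$ be the family of Theorem \ref{Thm:families} and let $F$ be one of its fibers. Since $X \cong B \times F$ as a smooth bundle, the fiber power $M_k$ is diffeomorphic to $B \times F^k$. By Theorem \ref{Thm:flow}, it admits a metric with $\Ric_g = -g$ for all large $k$.
\end{proof}

\end{document}
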